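\documentclass[12pt]{amsart}
\usepackage{amssymb, latexsym, amsmath, amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Non-flat embedded minimal disks with Euclidean volume growth in $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $n\ge4$ we construct non-flat properly embedded minimal hypersurfaces of $\R^{n+1}$ that are diffeomorphic to $\R^n$ and have Euclidean volume growth. Their rescalings are embedded minimal $n$-disks of bounded volume that converge to a union of crossing hyperplanes, so the Schoen--Simon curvature estimate for embedded disks fails in these dimensions. The method shares features with a construction of M. Calle and D. Lee.
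\end{abstract}

\maketitle

\section{Introduction}

An embedded minimal disk in $\R^3$ can have large curvature only if it has large area. More exactly, Schoen and Simon \cite{schoen-simon2} proved that an embedded minimal disk in a ball, with boundary in the boundary of the ball, satisfies an interior curvature estimate depending only on its area. It follows that a properly embedded minimal surface that is diffeomorphic to $\R^2$ and has quadratic area growth is a plane. Recall that a hypersurface $\Sigma^n\subset\R^{n+1}$ has Euclidean volume growth if $\Vol(\Sigma\cap B_R)\le CR^n$ for all $R$. One may ask, in any dimension, whether a properly embedded minimal $\R^n$ with Euclidean volume growth is a hyperplane. The entire graphs of Bombieri, De Giorgi and Giusti \cite{bdgg} show that it need not be when $n\ge8$. To our knowledge, the question was open for $3\le n\le7$. We answer it in the negative for every $n\ge4$.

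If the topological hypothesis is replaced by stability, the estimate does hold for $n\le6$, by another theorem of Schoen and Simon \cite{schoen-simon1}. In this range complete two-sided stable hypersurfaces are now known to be flat with no assumption on volume, the last case being due to Hong, Li and Wang \cite{hong-li-wang}. In the same range, Sharp \cite{sharp} showed that embedded minimal hypersurfaces of bounded volume and index have smooth limits. For surfaces, bounds on area and genus have the same effect; see Choi and Schoen \cite{choi-schoen}. Hsiang's minimal $3$-spheres in $\mathbf{S}^4$ \cite{hsiang} show that, in higher dimensions, a limit of closed hypersurfaces with bounded volume and fixed topology can have isolated singular points. In our examples the hypersurfaces are disks, and the singular set of the limit has codimension one in it.

Without an area bound, embedded minimal disks in $\R^3$ are described by the work of Colding and Minicozzi \cite{cm1}, \cite{cm2} and of Meeks and Rosenberg \cite{meeks-rosenberg}: the only complete ones are the plane and the helicoid. Some parts of this theory have recently been extended to $\R^4$. Aryan, McWeeney and Tinaglia \cite{amt} proved properness for complete embedded minimal hypersurfaces with bounded curvature and finite second Betti number, and Aryan and McWeeney \cite{am2} proved half-space theorems under topological hypotheses; see also \cite{am1}. The product of a helicoid with $\R^{n-2}$ is a non-flat embedded minimal $\R^n$, but its volume grows like $R^{n+1}$.

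Our construction shares its use of winding and reflection with that of Calle and Lee \cite{calle-lee}, who in turn build on Hoffman and White \cite{hoffman-white}. They solve a Plateau problem in a mean convex region that winds around an axis, prove embeddedness by showing that the solution misses its images under a one-parameter group of isometries, and complete it by Schwarz reflection. Since all the turns belong to a single disk, the number of turns can increase while the topology stays fixed. We use a similar winding to remove the infinite topology of Scherk's singly periodic surface, and obtain the following theorem. Here $\omega_n$ is the volume of the unit ball in $\R^n$ and $A$ is the second fundamental form.

\begin{theorem}\label{thm1}
For all integers $n\ge4$ and $k\ge2$ there is a complete, properly embedded minimal hypersurface $\Sigma\subset\R^{n+1}$ that is diffeomorphic to $\R^n$, has bounded curvature, and satisfies
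$$\lim_{R\to\infty}\frac{\Vol(\Sigma\cap B_R)}{\omega_nR^n}=k.$$

Moreover, for all large $R$, the hypersurface $\Sigma_R=(R^{-1}\Sigma)\cap\overline{B}_1$ is diffeomorphic to a closed $n$-ball, has boundary in $\partial B_1$, and has volume at most $k\omega_n$. As $R\to\infty$, $\Sigma_R$ converges in $B_1$ as a varifold, with multiplicity one, to $k$ hyperplanes that meet at equal angles along an $(n-1)$-dimensional subspace $Z$. The convergence is smooth away from $Z$, while $\int_{\Sigma_R\cap B}|A|^2\to\infty$ for every ball $B\subset B_1$ centered on $Z$.
\end{theorem}

Thus volume and topology control neither the curvature nor its $L^2$ norm. The density $k=2$ is the least at which sheets can meet along a set of codimension one, because a limit of embedded hypersurfaces is a cycle mod $2$ (see \cite{white}) and so the number of sheets must be even. Our construction needs five ambient dimensions, and we do not settle the case $n=3$.

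The saddle towers of Scherk and Karcher \cite{karcher} in $\C\times\R$ are shaped like the set $\{\Re z^k=\cos t\}$. They are assembled from minimal graphs, with $k$ graphs for each of the intervals on which $\cos t$ has a sign. Their topology is infinite because there are infinitely many such intervals. Our hypersurface in $\C\times\C\times\R$ is shaped like
\begin{equation}\label{model}
\Sigma^0=\{(z,w,t):\Re z^k=\Re(we^{-it})\}.
\end{equation}
For fixed $w\ne0$ this is again a tower. However, as $w$ goes once around the origin, each interval on which $\Re(we^{-it})$ is positive is carried to the next one. These intervals join up into a single contractible region, one side of a helicoid, and only $2k$ graphs are needed.

Other higher dimensional versions of Scherk's surfaces, of infinite topology, were found by Pacard \cite{pacard} and by Choe and Hoppe \cite{choe-hoppe}. One side of a helicoid serves as the domain of a boundary value problem in \cite{hoffman-white} and, for the Allen--Cahn equation, in \cite{dmp}. A linear precedent for a very intricate hypersurface with trivial topology is given by the spherical harmonics of Stern and Lewy with two nodal domains; see \cite{lewy}.

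Section~\ref{sect1} contains a barrier and the classical results that we use. In Section~\ref{sect2} we solve a Dirichlet problem over one side of a helicoid, reflect the solution, and prove that the resulting hypersurface is smooth. In Section~\ref{sect3} we determine its topology and the limit of its rescalings.

\section{Preliminaries}\label{sect1}

Until the end of Section~\ref{sect3} we take $n=4$, and we fix $k\ge2$. Constants $C$ may depend on $k$. We write points of $\R^5=\C\times\C\times\R$ as $X=(z,p)$, where $z=x+iy$ and $p=(w,t)\in\R^3$. Let
$$g(p)=\Re(we^{-it}),\qquad H=\{g=0\},\qquad V=\{g>0\},\qquad d(p)=\dist(p,H).$$
Then $H=\{(ise^{it},t):s,t\in\R\}$ is a helicoid. The region $V$ is connected, since the diffeomorphism $(w,t)\mapsto(we^{-it},t)$ takes it to a half-space. The functions $g$ and $|w|$ are invariant under the group $G$ of isometries generated by
$$T_s(w,t)=(e^{is}w,t+s),\quad s\in\R,\qquad\text{and}\qquad\kappa(w,t)=(\bar w,-t).$$
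The map $(w,t)\mapsto(-w,t)$ changes the sign of $g$.

The function $\psi=g/\sqrt{1+|w|^2}$ is bounded, together with each of its derivatives. Put $q=(1+|w|^2)^{-1}$ and $\phi=\arg w-t$. A computation in cylindrical coordinates gives
\begin{equation}\label{psi}
\psi^2=(1-q)\cos^2\phi,\qquad|\nabla\psi|^2=q^3\cos^2\phi+\sin^2\phi,\qquad\Delta\psi=-(1+q+3q^2)\psi .
\end{equation}
In particular $|\nabla\psi|=1$ on $H$. Hence $H$ has {\it bounded geometry}: its second fundamental form and the derivatives of that form are bounded, and it has a tubular neighborhood of uniform width. The next lemma expresses the fact that $V$ is thin.

\begin{lemma}\label{superharmonic}
The $G$-invariant function $\Psi=\psi-\psi^2/4$ has bounded derivatives, and it satisfies $0\le\Psi\le1$ and $\Delta\Psi\le-1/4$ on $\overline V$.
\end{lemma}

\begin{proof}
On $\overline V$ we have $0\le\psi\le1$, and $\Delta\psi\le-\psi\le-\psi^2$ by \eqref{psi}. Therefore
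$$\Delta\Psi=\Big(1-\frac{\psi}{2}\Big)\Delta\psi-\frac12|\nabla\psi|^2\le-\frac12\big(\psi^2+|\nabla\psi|^2\big).$$
Since $1-q+q^3\ge1/2$ for $0\le q\le1$, \eqref{psi} also gives $\psi^2+|\nabla\psi|^2\ge1/2$.
\end{proof}

We will solve the minimal surface equation
$$\mathcal{Q}u=\Delta u-\frac{u_iu_ju_{ij}}{1+|Du|^2}=0$$
on an unbounded domain $\Omega$. A continuous function $v$ is a {\it subsolution} if, on every closed ball in $\Omega$, each solution that is at least $v$ on the boundary is at least $v$ inside. Supersolutions are defined by reversing the inequalities. We need the gradient estimate of Bombieri, De Giorgi and Miranda \cite{bdgm} (see also Chapter 16 of \cite{gilbarg-trudinger}):

\begin{theorem}\label{gradient}
If $u\ge0$ solves $\mathcal Qu=0$ in $B_r(\zeta)\subset\R^m$, then $|Du(\zeta)|\le C\exp(Cu(\zeta)/r)$, where $C$ depends only on $m$.
\end{theorem}

We also need the existence and boundary regularity theory of Jenkins and Serrin \cite{jenkins-serrin} (see Chapters 13, 14 and 16 of \cite{gilbarg-trudinger}), in the following form:

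\begin{theorem}\label{dirichlet}
Let $\Omega\subset\R^m$ be a domain whose boundary is smooth, weakly mean convex and of bounded geometry. Let $u_-\le u_+$ be a subsolution and a supersolution, both continuous on $\overline\Omega$. Let $u$ be the supremum of all subsolutions $v\in C^0(\overline\Omega)$ with $v\le u_+$ in $\Omega$ and $v\le u_-$ on $\partial\Omega$. Then $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$, $\mathcal Qu=0$, and $u=u_-$ on $\partial\Omega$.

Suppose further that $\zeta\in\partial\Omega$ and that the oscillation of $u$ on $\Omega\cap B_r(\zeta)$ is at most $M$. Then:
\begin{enumerate}
\item The modulus of continuity of $u$ at $\zeta$ is controlled by $r$, $M$, $\Omega$ and the modulus of continuity of the boundary values.
\item If the boundary values are the restriction of an affine function $\ell$ on $\partial\Omega\cap B_r(\zeta)$, then $u$ is smooth on $\overline\Omega\cap B_{r/2}(\zeta)$, and its derivatives there are bounded in terms of $r$, $M$, $\Omega$ and $|D\ell|$.
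\end{enumerate}
\end{theorem}

These facts are usually stated for bounded domains, but their proofs are local. Perron's method uses only solvability on balls and Theorem~\ref{gradient}. The Jenkins--Serrin barriers, which are smooth extensions of boundary data plus a function of the distance to $\partial\Omega$, can be given any prescribed height on a thin collar. They are localized at $\zeta$ by adding a multiple of $|\cdot-\zeta|^2$ to the data.

Finally, we recall Allard's regularity theorem \cite{allard}:

\begin{theorem}\label{allard}
There are $\epsilon_1,\gamma,C>0$ with the following property. Suppose that a stationary integral $4$-varifold in $B_r(X)\subset\R^5$ has $X$ in its support and has mass at most $(1+\epsilon_1)\omega_4r^4$. Then in $B_{\gamma r}(X)$ its support is a smooth graph over a hyperplane, with gradient at most $1$ and with $|A|\le C/r$.
\end{theorem}

\section{The embedded minimal hypersurface $\Sigma$}\label{sect2}

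Let $c=\cot(\pi/2k)>0$, and consider the wedge and the domain
$$U=\Big\{z:|\arg z|<\frac{\pi}{2k}\Big\}=\{x>c|y|\},\qquad\Omega=\{(y,p):y\in\R,\ p\in V\}\subset\R^4 .$$
The boundary $\partial\Omega=\R\times H$ is minimal and has bounded geometry. We look for a minimal hypersurface in $U\times V$ with boundary $\partial U\times H$, in the form of a graph $x=u(y,p)$.

\begin{lemma}\label{existence}
There is a solution $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$ of $\mathcal Qu=0$ such that:
\begin{enumerate}
\item $u=c|y|$ on $\partial\Omega$, and $c|y|<u\le c|y|+C$ in $\Omega$.
\item $u$ is invariant under $G$ and under $y\mapsto-y$.
\item For every $r>0$, $u$ is smooth on the subset of $\overline\Omega$ where $\max\{|y|,d\}\ge r$, and $Du$ and $D^2u$ are bounded there.
\item As $|y|\to\infty$, both $u-c|y|$ and $D(u-c|y|)$ tend to $0$, uniformly in $p$.
\end{enumerate}
\end{lemma}

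\begin{proof}
The function $u_-=c|y|$ is the maximum of two linear solutions, and so it is a subsolution. For $\epsilon>0$, let $L=8c/\epsilon$ and
$$v_\epsilon=c\sqrt{y^2+L^2}+\epsilon\Psi(p).$$
The mixed derivatives of $v_\epsilon$ in $y$ and $p$ vanish, and $0<\partial_y^2v_\epsilon\le\epsilon/8$. By Lemma~\ref{superharmonic},
$$\mathcal Qv_\epsilon\le\partial_y^2v_\epsilon+\epsilon\Delta\Psi+\epsilon^3|\nabla\Psi|^2|\nabla^2\Psi|\le\frac\epsilon8-\frac\epsilon4+C\epsilon^3,$$
which is negative for all $\epsilon$ up to some $\epsilon_0$. The functions $v_\epsilon$, $0<\epsilon\le\epsilon_0$, are uniformly Lipschitz, so their infimum $u_+$ is a continuous supersolution. Since
$$0\le v_\epsilon-c|y|\le\epsilon+\min\Big\{cL,\frac{cL^2}{2|y|}\Big\},$$
the difference $u_+-u_-$ is nonnegative and bounded, and it tends uniformly to $0$ as $|y|\to\infty$.

Let $u$ be given by Theorem~\ref{dirichlet}. Since $u\ge u_-$ and $\Omega$ is connected, the strong maximum principle gives $u>cy$ and $u>-cy$ in $\Omega$. This proves (1). Property (2) holds because $\Omega$, $u_-$ and $u_+$ have these symmetries.

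By (1), the oscillation of $u$ on unit balls is uniformly bounded. The boundary values are linear on each side of $\{y=0\}$. Hence (3) follows from part (2) of Theorem~\ref{dirichlet} at points near $\partial\Omega$, and from Theorem~\ref{gradient} and interior elliptic estimates at the other points. Finally, $u-c|y|\to0$ because $u\le u_+$. Interpolating between this and the bound on $D^2u$ for $|y|\ge1$ gives (4).
\end{proof}

The graph of $u$ divides $\overline U\times\overline V$ into two regions. We write
$$S=\{x=u(y,p)\},\qquad E=\{c|y|\le x\le u(y,p)\},\qquad P=\{x\ge u(y,p)\},$$
where in each case $(y,p)\in\overline\Omega$. The isometry
$$\tau(z,w,t)=(e^{i\pi/k}z,-w,t)$$
has order $2k$, and it changes the signs of both $\Re z^k$ and $g$. We define
$$\Sigma=\bigcup_{j=0}^{2k-1}\tau^jS,\qquad\hat E=\bigcup_{j=0}^{2k-1}\tau^jE,\qquad\hat P=\bigcup_{j=0}^{2k-1}\tau^jP,$$
and
$$\mathcal C=\{\Re z^k=0\},\qquad Z=\{z=0\},\qquad\Gamma=\{0\}\times H.$$
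Thus $\mathcal C$ is a union of $k$ hyperplanes through $Z$, and $\Sigma$ is a closed set. By Lemma~\ref{existence}(1), the interiors of the $2k$ pieces of $\Sigma$ lie over disjoint open wedges in $\C$. Two consecutive pieces meet along the product of $H$ with the ray that separates their wedges, and all of the pieces contain $\Gamma$.

\begin{lemma}\label{reflection}
$\Sigma\setminus\Gamma$ is a smooth embedded minimal hypersurface.
\end{lemma}

\begin{proof}
By symmetry it is enough to consider a point $X=(z_0,p_0)$ with $z_0\neq0$, $\arg z_0=\pi/2k$ and $p_0\in H$. Near $X$ we have $\Sigma=S\cup\tau S$. By Lemma~\ref{existence}(3), both pieces are smooth up to their common boundary $\partial U\times H$.

Let $t_0$ be the height of $p_0$, and let $\sigma$ be the rotation of $\R^3$ by $\pi$ about the line $H\cap\{t=t_0\}$. Then $\sigma$ is the composition of $T_{t_0}\kappa T_{-t_0}\in G$ with $(w,t)\mapsto(-w,t)$. By Lemma~\ref{existence}(2), the isometry
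$$F(z,p)=(e^{i\pi/k}\bar z,\sigma(p))$$
therefore takes $S$ to $\tau S$. It fixes $X$. The normal plane of $\partial U\times H$ at $X$ is spanned by the normal to the ray in $\C$ and the normal to $H$ at $p_0$, and $dF$ reverses both of them. So the conormals of $S$ and $\tau S$ at $X$ are opposite.

This holds at every such $X$. Consequently $\Sigma$ is locally the graph of a $C^1$ function that solves the minimal surface equation on both sides of a smooth hypersurface. Such a function is a weak solution, and hence it is smooth.
\end{proof}

The delicate part of the construction is the surface $\Gamma$, where the boundary of $S$ has a corner. We will show that $\Sigma$ is tangent to $\C\times H$ there and has density one. The first step is to show that $u$ has infinite slope at the corner.

\begin{lemma}\label{slope}
For each $\Lambda>0$ there is a $\delta>0$ such that $u(y,p)\ge\Lambda\,d(p)$ whenever $d(p)<\delta$. In particular, $d(p)\le|z|/\Lambda$ at all points $(z,p)\in\hat P$ with $d(p)<\delta$.
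\end{lemma}

\begin{proof}
Let
$$\mu=\lim_{\delta\to0}\ \inf\Big\{\frac{u(y,p)}{d(p)}:(y,p)\in\Omega,\ d(p)<\delta\Big\}\in[0,\infty],$$
and suppose that $\mu<\infty$. Choose $(y_j,p_j)$ with $d_j=d(p_j)\to0$ and $u(y_j,p_j)/d_j\to\mu$. Since $u\ge c|y|$, the ratios $y_j/d_j$ are bounded.

Translate the point of $H$ nearest to $p_j$ to the origin, rotate $\R^3$ so that the inward normal there is a fixed vector, and dilate the graph by $1/d_j$. The domains converge to a half-space $\Omega_\infty=\{(y,p):s(p)>0\}$, where $s$ is a linear coordinate on $\R^3$, and the rescaled distance functions converge to $s$. On each compact subset of $\Omega_\infty$, the rescaled solutions $u_j$ satisfy
\begin{equation}\label{lower}
u_j\ge c|y|\qquad\text{and}\qquad u_j\ge\mu s-o(1).
\end{equation}

Let $\mathcal O$ be the set of $\zeta\in\Omega_\infty$ for which there are points $\zeta_j\to\zeta$ with $u_j(\zeta_j)\to\mu s(\zeta)$. After passing to a subsequence, $\mathcal O$ contains the limit of the rescaled points $(y_j,p_j)$. It is closed in $\Omega_\infty$ by a diagonal argument. To see that it is open, let $\zeta\in\mathcal O$. Near $\zeta$, Theorem~\ref{gradient} gives $|Du_j|\le C'\exp(C'u_j)$ with $C'$ independent of $j$. Integrating along segments from $\zeta_j$, we find a fixed ball about $\zeta$ on which the $u_j$ are uniformly bounded. Any subsequential limit on this ball is a solution that lies above $\mu s$ and touches it at $\zeta$. By the strong maximum principle it equals $\mu s$, and so the ball lies in $\mathcal O$.

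It follows that $\mathcal O=\Omega_\infty$. But then \eqref{lower} gives $\mu s\ge c|y|$ on all of $\Omega_\infty$, which is false. Hence $\mu=\infty$. The last statement follows because $|z|\ge x\ge u$ on $P$, and both $|z|$ and $d$ are invariant under $\tau$.
\end{proof}

The second step is to compare $S$ with each of the two faces of $U\times V$.

\begin{lemma}\label{volume}
For every open ball $B\subset\R^5$,
\begin{eqnarray}
\Vol(\Sigma\cap B)&\le&\Vol\big((\C\times H)\cap B\big)+\Vol(\hat P\cap\partial B),\label{vol1}\\
\Vol(\Sigma\cap B)&\le&\Vol(\mathcal C\cap B)+\Vol(\hat E\cap\partial B).\label{vol2}
\end{eqnarray}
\end{lemma}

\begin{proof}
Extend the unit normal of $S$ to the vector field $N=(1,-Du)/\sqrt{1+|Du|^2}$ on $\C\times V$, independent of $x$. It has unit length and zero divergence. Apply the divergence theorem on $P\cap B\cap\{d>\eta\}$ and let $\eta\to0$. This gives
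$$\Vol(S\cap B)\le\Vol\big((U\times H)\cap B\big)+\Vol(P\cap\partial B).$$
Now do the same on $E\cap B\cap\{d>\eta\}$. The volume of $E\cap B\cap\{d=\eta\}$ tends to $0$, because $u-c|y|$ is continuous and vanishes on $\partial\Omega$. This gives
$$\Vol(S\cap B)\le\Vol\big((\partial U\times V)\cap B\big)+\Vol(E\cap\partial B).$$
The same inequalities hold for the images of these sets under $\tau^j$, and we add them. Up to sets of measure zero, the sets $\tau^j(U\times H)$ cover $\C\times H$ exactly once. The sets $\tau^j(\partial U\times V)$ cover $\mathcal C$ exactly once, since each ray bounds two wedges, one paired with $\{g>0\}$ and the other with $\{g<0\}$.
\end{proof}

\begin{proposition}\label{smooth}
$\Sigma$ is a smooth, complete, properly embedded minimal hypersurface with bounded curvature. Moreover, there is an $r_0>0$ with the following properties, where $\nu$ is a unit normal of $\Sigma$:
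\begin{enumerate}
\item If $X\in\Sigma$, $X_0\in\Gamma$ and $|X-X_0|<r_0$, then $|\nu(X)\cdot n_0|\ge1/2$, where $n_0$ is the unit normal of $\C\times H$ at $X_0$.
\item $Du$ is bounded on the part of $S$ at distance at least $r_0$ from $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda$ be large, let $\delta$ be as in Lemma~\ref{slope}, and take $X_0\in\Gamma$ and a small $r<\delta$. By that lemma, $\hat P\cap\partial B_r(X_0)$ lies within distance $r/\Lambda$ of $\C\times H$. Since $H$ has bounded geometry, \eqref{vol1} gives
\begin{equation}\label{density}
\Vol(\Sigma\cap B_r(X_0))\le\Big(1+\frac{C}{\Lambda}+Cr\Big)\omega_4r^4,
\end{equation}
with $C$ independent of $X_0$, $\Lambda$ and $r$.

Next we show that $\Sigma$ is stationary. Since $\Gamma$ is two-dimensional, the part of its $r$-neighborhood in a given compact set is covered by $O(r^{-2})$ balls of radius $2r$ centered on $\Gamma$. By \eqref{density}, $\Sigma$ has volume $O(r^2)$ there. Let $\chi$ be a cutoff function that vanishes near $\Gamma$, equals $1$ outside the $r$-neighborhood, and has $|\nabla\chi|\le C/r$. For a compactly supported vector field $Y$, Lemma~\ref{reflection} gives $\int_\Sigma\operatorname{div}_\Sigma(\chi Y)=0$. Hence $\int_\Sigma\operatorname{div}_\Sigma Y=O(r)$, and we let $r\to0$.

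Fix $\Lambda$ and then $r$, independently of $X_0$, so that the factor in \eqref{density} is at most $1+\epsilon_1$. By Theorem~\ref{allard}, $\Sigma$ is a smooth graph with bounded curvature in $B_{\gamma r}(X_0)$. Since $\Sigma\subset\hat P$ and Lemma~\ref{slope} holds for every $\Lambda$, the tangent space of $\Sigma$ at $X_0$ is that of $\C\times H$. So (1) holds for a sufficiently small $r_0<\gamma r$.

The point of $S$ over $(y,p)$ has distance $(u^2+y^2+d^2)^{1/2}$ from $\Gamma$. By part (1) of Theorem~\ref{dirichlet}, $u\to0$ uniformly as $\max\{|y|,d\}\to0$. Therefore $\max\{|y|,d\}$ has a positive lower bound where this distance is at least $r_0$. Lemma~\ref{existence}(3) then gives (2) and bounds the curvature there. Finally, $\Sigma$ is complete and properly embedded because it is a closed submanifold of $\R^5$.
\end{proof}

\section{The topology of $\Sigma$ and the limit of its rescalings}\label{sect3}

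The screw motions $T_s$ act on $\R^5$, fixing $z$. They commute with $\tau$ and therefore preserve $\Sigma$. Their generator $K=(0,iw,1)$ is tangent to $\Sigma$ and transverse to $\{t=0\}$, so $M=\Sigma\cap\{t=0\}$ is a smooth $3$-manifold. The map
\begin{equation}\label{product}
M\times\R\to\Sigma,\qquad(m,s)\mapsto T_s(m),
\end{equation}
is a diffeomorphism, and $|T_s(m)|^2=|m|^2+s^2$.

\begin{lemma}\label{topology}
$M$ is diffeomorphic to $\R^3$.
\end{lemma}

\begin{proof}
The set $\Sigma^0$ in \eqref{model} is invariant under $\tau$. It is the union of the images under $\tau^j$ of
$$S^0=\{(z,p):z\in\overline U,\ \Re z^k=g(p)\}.$$
In $U$ we have $\partial_x\Re z^k=k\Re z^{k-1}>0$. So, for fixed $y$, the function $\Re z^k$ increases strictly from $0$ to $\infty$ as $x$ goes from $c|y|$ to $\infty$. Hence $S^0$ is the graph of a continuous function on $\overline\Omega$ that equals $c|y|$ on $\partial\Omega$ and is larger than $c|y|$ in $\Omega$.

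Projection in the $x$ direction is thus a homeomorphism $S\to S^0$. It preserves $p$ and is the identity on $\partial U\times H$. It extends $\tau$-equivariantly to a homeomorphism $\Sigma\to\Sigma^0$ that preserves $t$. Therefore $M$ is homeomorphic to $\{(z,w):\Re w=\Re z^k\}$, which is a graph over $\R^3$. Homeomorphic smooth $3$-manifolds are diffeomorphic, by the theorems of Moise \cite{moise} and Munkres \cite{munkres}.
\end{proof}

\begin{lemma}\label{balls}
For all large $R$, the function $|m|^2$ has $R^2$ as a regular value on $M$, and $M\cap\overline B_R$ is diffeomorphic to a closed $3$-ball.
\end{lemma}

\begin{proof}
We first show that the critical points of $|m|^2$ form a bounded set. By \eqref{product}, such a point $X$ is also critical for $|X|^2$ on $\Sigma$, and so $X=\pm|X|\nu$. We may assume that $X\in S$. It is enough to find a unit vector $e$ with
$$|\nu(X)\cdot e|\ge1/C\qquad\text{and}\qquad|X\cdot e|\le C,$$
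since then $|X|\le C^2$. Fix a large $y_0$. There are three cases.

If $|y|\ge y_0$, let $e$ be the normal of the half-hyperplane $x=c|y|$ on the same side of $\{y=0\}$ as $X$. The two inequalities follow from parts (4) and (1) of Lemma~\ref{existence}.

If $|y|\le y_0$ and $\dist(X,\Gamma)\ge r_0$, let $e=\partial_x$. The inequalities follow from Proposition~\ref{smooth}(2) and the bound $0\le u\le cy_0+C$.

If $|X-X_0|<r_0$ for some $X_0=(0,p_0)\in\Gamma$, let $e=n_0$. The first inequality is Proposition~\ref{smooth}(1). Write $p_0=(ise^{it_0},t_0)$, and note that $|t_0|<r_0$ because $X$ has $t=0$. At $p_0$ we have $p_0\cdot\nabla g=st_0$ and $|\nabla g|=\sqrt{1+s^2}$. Hence $|X_0\cdot e|\le|t_0|$, and $|X\cdot e|\le2r_0$.

The function $|m|^2$ is proper on $M$. So for large $R$, the part of $M$ outside $B_R$ is diffeomorphic to $(M\cap\partial B_R)\times[0,\infty)$. Since $M\cong\R^3$ has one end and is simply connected at infinity, $M\cap\partial B_R$ is a $2$-sphere. By Alexander's theorem \cite{alexander}, the compact region that it bounds is a ball.
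\end{proof}

We now identify the limit of the rescalings.

\begin{proposition}\label{limit}
We have $\Vol(\Sigma\cap B_R(X))\le k\omega_4R^4$ for all $X\in\R^5$ and $R>0$. As $R\to\infty$, the hypersurfaces $R^{-1}\Sigma$ converge as varifolds to $\mathcal C$ with multiplicity one, smoothly away from $Z$. For every ball $B$ centered on $Z$, we have $\int_{(R^{-1}\Sigma)\cap B}|A|^2\to\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{existence}(1), $\hat E$ lies within a bounded distance of $\mathcal C$. So \eqref{vol2} gives
$$\Vol(\Sigma\cap B_R(X))\le k\omega_4R^4+CR^3.$$
The volume ratio is nondecreasing in $R$ by the monotonicity formula, and the first statement follows.

The piece $R^{-1}S$ is the graph of $R^{-1}u(Ry,Rp)$ over $R^{-1}\overline\Omega$. By Lemma~\ref{existence}(4), the difference between this function and $c|y|$ tends to $0$ in $C^1$ on $\{|y|\ge\eta\}$, for each $\eta>0$. So, away from $Z$, the difference between the varifolds $R^{-1}S$ and $R^{-1}(\partial U\times V)$ tends to zero. The images of the second one under $\tau^j$ add up to $\mathcal C$. By the volume bound and a covering argument, the volume of $R^{-1}\Sigma$ in the $\eta$-neighborhood of a compact subset of $Z$ is $O(\eta)$, uniformly in $R$. This proves the varifold convergence. The convergence is smooth away from $Z$ by Theorem~\ref{allard}.

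For the last statement, we claim that there are $\rho,\eta>0$ such that
\begin{equation}\label{curvature}
\int_{\Sigma\cap B_\rho(X)}|A|^2\ge\eta\qquad\text{for all }X\in Z.
\end{equation}
Otherwise there are $X_j\in Z$ with $\int_{\Sigma\cap B_j(X_j)}|A|^2\to0$. The translates $\Sigma-X_j$ are embedded and have uniform bounds on curvature and volume ratios. So a subsequence converges smoothly, possibly with multiplicity, to a finite union of disjoint hyperplanes. These hyperplanes are parallel. On the other hand, $\mathcal C$ is invariant under translations along $Z$, and each of its points is within a fixed distance of $\Sigma$ by Lemma~\ref{existence}(1). The same is then true of the limit, which is impossible because $k\ge2$. This proves the claim.

If $B$ is centered on the $3$-plane $Z$ and $R$ is large, then $RB$ contains at least $c'R^3$ disjoint balls of radius $\rho$ centered on $Z$, where $c'>0$ is independent of $R$. By \eqref{curvature},
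$$\int_{(R^{-1}\Sigma)\cap B}|A|^2=R^{-2}\int_{\Sigma\cap RB}|A|^2\ge c'\eta R\to\infty.\qedhere$$
\end{proof}

It remains to assemble these statements in each dimension.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Given $n\ge4$, consider $\Sigma\times\R^{n-4}\subset\R^{n+1}$. By Proposition~\ref{smooth} it is complete, properly embedded and minimal, with bounded curvature. By Proposition~\ref{limit} its rescalings converge to $\mathcal C\times\R^{n-4}$ in the way stated in the theorem. In particular its volume ratios about the origin tend to $k$, and by monotonicity they are at most $k$.

By \eqref{product}, this hypersurface is diffeomorphic to $M\times\R^{n-3}$, and so to $\R^n$ by Lemma~\ref{topology}. Its intersection with $\overline B_R$ corresponds to
$$\{(m,s)\in M\times\R^{n-3}:|s|^2\le R^2-|m|^2\}.$$
For large $R$, Lemma~\ref{balls} gives a diffeomorphism $\xi$ from $M\cap\overline B_R$ to the closed unit ball of $\R^3$. Both $R^2-|m|^2$ and $1-|\xi(m)|^2$ are defining functions for the boundary, so their quotient $\beta=(R^2-|m|^2)/(1-|\xi(m)|^2)$ is smooth and positive. The map $(m,s)\mapsto(\xi(m),s/\sqrt{\beta(m)})$ is then a diffeomorphism from the set above onto the closed unit ball of $\R^n$.
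\end{proof}

\end{document}
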